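\documentclass[11pt, letterpaper]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Oi}{\mathcal{O}_{\infty}}
\newcommand{\kk}{\mathit{KK}}
\newcommand{\eps}{\varepsilon}
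\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{propo}[theor]{Proposition}
\newtheorem{corol}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{remar}[theor]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The range of the invariant in real rank zero]{The range of the invariant for $\cZ$-stable $C^{*}$-algebras of real rank zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a monoid is the Murray--von Neumann semigroup of a separable, nuclear, $\cZ$-stable $C^{*}$-algebra of real rank zero if and only if it is a countable, conical refinement monoid which is almost unperforated and weakly divisible. The ideal lattice is unrestricted, and finite and infinite subquotients may be mixed. For algebras whose ideals satisfy the UCT, the ideal-related $\kk$-class can be prescribed at the same time. It follows that every countable, conical refinement monoid becomes the monoid of an exchange ring once a single prime is inverted.
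\end{abstract}

\maketitle

\section{Introduction}

A $K$-theoretic description of a class of $C^{*}$-algebras has two halves: an isomorphism theorem, and a list of the values that the invariant can take. For AF-algebras, the second half is the theorem of Edward Effros, David Handelman, and Chao-Liang Shen \cite{EHS}. It recognizes the ordered $K_{0}$-groups by two axioms, however complicated the ideal lattice may be. For a general $C^{*}$-algebra $\fA$ of real rank zero, the ordered group has to be replaced by the Murray--von Neumann semigroup $V(\fA)$. This is a conical refinement monoid \cite{Zh, AGOP}, and it determines the ideal lattice, the ordered $K_{0}$-groups of all subquotients, and the Cuntz semigroup.

Which monoids occur? There are answers for stably finite inductive limits \cite{EG}, for simple purely infinite algebras \cite{Ror95, ER}, and for inductive limits of Cuntz algebras \cite{GPW}. In these results the subquotients are all finite or all infinite. Algebras of mixed type have mostly been studied through graph $C^{*}$-algebras. Their monoids were computed in \cite{AMP}, and the range of their $K$-theory was determined in \cite{EKTW} for one non-trivial ideal and in \cite{ABK} for purely infinite algebras with finitely many ideals. James Gabe and Efren Ruiz \cite{GR} showed that classification can succeed with mixed type and infinitely many ideals at once, by treating tight $C^{*}$-algebras over $\N \cup \{\infty\}$ with AF and Kirchberg fibers. See \cite{ERRS, BM} for later classification results. To our knowledge, no published range theorem allows both mixed type and an arbitrary ideal lattice.

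In this paper, we prove such a theorem for all separable, nuclear, $\cZ$-stable $C^{*}$-algebras of real rank zero. Theorem~\ref{t:monoid} says that their monoids are exactly the countable, conical refinement monoids which are almost unperforated and weakly divisible, and that each of these comes from a crossed product of an AF-algebra by $\Z$. Theorem~\ref{t:main} adds the rest of ideal-related $K$-theory. By Kirchberg's theorem, the ideal-related $\kk$-class of $\fA$ is the same thing as the algebra $\fA \otimes \Oi \otimes \K$. We show that, for algebras whose ideals satisfy the UCT, the only relation between this algebra and $V(\fA)$ is that they have the same ideals with the same $K_{0}$-groups.

The usual method is to write the invariant as an inductive limit of invariants of building blocks. No such decomposition is known for our monoids, which need not be cancellative and may have torsion. We instead pull the order back to a torsion-free resolution of the $K_{0}$-groups, and form a fiber product with an auxiliary dimension group having the same ideals. The result is a dimension group, even if the monoid has properly infinite elements. A single automorphism then imposes the relations and removes the auxiliary traces. For simple purely infinite algebras, crossed product models of this kind are due to R{\o}rdam \cite{Ror95}. To identify our algebras we prove a $K$-theoretic criterion for real rank zero (Theorem~\ref{t:rr0}). To prescribe the $\kk$-class we use an extension by a $\kk$-contractible ideal which carries all the traces.

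A second reason for studying the question comes from ring theory. Goodearl \cite{Go} asked which monoids arise from von Neumann regular rings, and the same question is asked of exchange rings, a class which includes the $C^{*}$-algebras of real rank zero \cite{AGOP}. For regular rings, Wehrung \cite{We} found an obstruction in cardinality $\aleph_{2}$, and Ara, Bosa, and Pardo \cite{ABP} realized all finitely generated conical refinement monoids. The \emph{wild} monoids, which are not inductive limits of finitely generated ones, have mostly been treated one example at a time \cite{AG}. Corollary~\ref{c:invert} solves the problem for exchange rings, for every countable conical refinement monoid, after inverting one prime.

\section{Preliminaries}

In this section, we fix notation, state the results on ideal-related $\kk$-theory that will be needed, and prove some facts about refinement monoids.

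We write $\cZ$ for the Jiang--Su algebra and $\cQ$ for the universal UHF-algebra. Compact sets need not be Hausdorff. A \emph{trace} is non-zero, densely finite and lower semicontinuous. If $e$ is a full projection in $\fA$, restriction identifies the traces on $\fA$ with the positive multiples of the tracial states on $e\fA e$. The set $T(e\fA e)$ of tracial states may be empty, and conditions on all traces are then vacuous. Following \cite{PR}, we call $\fA$ \emph{$K_{0}$-liftable} if $K_{0}(\fJ) \to K_{0}(\fJ/\fI)$ is surjective, or equivalently $K_{1}(\fI) \to K_{1}(\fJ)$ is injective, for all ideals $\fI \subseteq \fJ$. Real rank zero implies this property.

\subsection{$C^{*}$-algebras over topological spaces}
Let $X$ be a second countable sober space with lattice of open sets $\OO(X)$. A \emph{$C^{*}$-algebra over $X$} is a $C^{*}$-algebra $\fA$ with a map $U \mapsto \fA(U)$ from $\OO(X)$ to its ideals which preserves suprema and finite infima. It is \emph{tight} if this map is bijective. We say that $\fA$ has \emph{UCT ideals} if each $\fA(U)$ satisfies the UCT. A $*$-homomorphism $\fA \to \fB$ of tight algebras is \emph{$X$-full} if it takes full elements of $\fA(U)$ to full elements of $\fB(U)$ for every $U$. The following hold for separable, nuclear $C^{*}$-algebras over $X$.
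\begin{itemize}
\item[(K1)] The groups $E(X;\fA,\fB)$ form a triangulated category in which mapping cone triangles are exact. If $\fA$ and $\fB$ have UCT ideals, a class is invertible as soon as it induces isomorphisms $K_{*}(\fA(U)) \to K_{*}(\fB(U))$ for all $U$ \cite{DM}.
\item[(K2)] If $\fA$ is tight, then $\kk(X;\fA,\fB) \cong E(X;\fA,\fB)$ naturally \cite{Ga22}.
\item[(K3)] Let $\fA$ and $\fB$ be tight, with $\fB$ stable and $\Oi$-stable. Every class in $\kk(X;\fA,\fB)$ contains an $X$-full $*$-homomorphism, which is unique up to asymptotic unitary equivalence by unitaries in the minimal unitization of $\fB$. If $\fA$ is also stable and $\Oi$-stable, every invertible class contains an $X$-equivariant isomorphism \cite{Ki, Ga24}.
\end{itemize}

\subsection{Structural properties of refinement monoids}
Monoids are abelian, and $a \leq b$ means that $a + c = b$ for some $c$. A monoid is \emph{conical} if $a+b=0$ implies $a=0$. It is a \emph{refinement monoid} if every equation $a_{1}+a_{2}=b_{1}+b_{2}$ has a \emph{refinement}, that is, a $2 \times 2$ matrix $(c_{ij})$ with row sums $a_{i}$ and column sums $b_{j}$.

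\begin{defin}
A monoid is \emph{almost unperforated} if $(k+1)a \leq kb$ implies $a \leq b$, and \emph{weakly divisible} if each element has the form $2b+3c$. A \emph{pure refinement monoid} is a countable, conical refinement monoid with both properties.
\end{defin}

Let $M$ be a countable, conical refinement monoid. Its ideals (hereditary submonoids) form a distributive algebraic lattice. By Stone duality this lattice is $\OO(X)$ for a sober space $X$ with a countable base of compact open sets, which we call the \emph{spectrum} of $M$. Let $M(U)$ be the ideal corresponding to $U$, and let $G(U)$ be its Grothendieck group. The maps $G(U) \to G(V)$ for $U \subseteq V$ need not be injective. The ideal generated by $a \in M$ corresponds to a compact open set $\supp a$. For compact open $U$, set
\[
M_{U} = \{ a \in M : \supp a = U \},
\]
and let $S(U)$ be the set of non-zero homomorphisms $G(U) \to \R$ which are non-negative on $M(U)$. We write $w \prec a$ if $a = w + c$ for some $c$ with $\supp c = \supp a$.

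\begin{lemma}\label{l:monoid}
Let $M$ be a countable, conical, weakly divisible refinement monoid.
\begin{itemize}
\item[(1)] If $a \in M_{U}$ and $n \geq 1$, then $a = nb + (n+1)c$ for some $b,c \in M_{U}$.
\item[(2)] If $W \subseteq \supp a \cap \supp b$ is compact and open, there is $w \in M_{W}$ with $w \prec a$ and $w \prec b$.
\item[(3)] Let $(c_{ij})$ refine $a_{1}+a_{2}=b_{1}+b_{2}$, and let $Y$ be the intersection of the supports of $a_{1},a_{2},b_{1},b_{2}$. Then $\supp a_{i} \cap \supp b_{j} = \supp c_{ij} \cup Y$. For every compact open $W \subseteq Y$ there is a refinement whose entries have supports $\supp c_{ij} \cup W$.
\item[(4)] The sequence $G(U \cap V) \to G(U) \oplus G(V) \to G(U \cup V)$, with maps $g \mapsto (g,-g)$ and addition, is exact.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Iterating weak divisibility gives $a = \sum n_{j}y_{j}$ with all $n_{j}$ as large as we like. Write $n_{j} = np_{j}+(n+1)q_{j}$ with $p_{j},q_{j} \geq 1$.

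(2) We first show that if $\supp m \subseteq \supp a$, then some $w \leq m,a$ has the same support as $m$. Write $m = m_{1}+\dots+m_{k}$ with $m_{i} \leq a$. Suppose $w$ works for $m_{1}+\dots+m_{i-1}$, and write $a = w+r$. Then $m_{i} = s+t$ with $s \leq w$ and $t \leq r$, and $w+t$ works for $m_{1}+\dots+m_{i}$. Now use (1) to find $a' \prec a$ and $b' \prec b$ with the supports of $a$ and $b$. Apply the above to any $m \in M_{W}$ and $a'$, and then to the result and $b'$.

(3) Put $C_{ij} = \supp c_{ij}$. Distributivity gives the first claim and $Y = (C_{12} \cap C_{21}) \cup (C_{11} \cap C_{22})$. So $W = W' \cup W''$ with compact open sets $W' \subseteq C_{12} \cap C_{21}$ and $W'' \subseteq C_{11} \cap C_{22}$. Choose $w \in M_{W'}$ with $w \prec c_{12}, c_{21}$. Remove $w$ from these two entries without changing their supports, and add it to the other two. Then do the same for $W''$ with the two diagonals exchanged.

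(4) An element of the kernel is $(a-a',b-b')$ with $a+b+c=a'+b'+c$ for some $c \in M(U)+M(V)$. Absorbing the two parts of $c$ into the other terms, we may assume $c=0$. The off-diagonal entries of a refinement lie in $M(U \cap V)$, and their difference is the required element.
\end{proof}

The halving step in the next proof is taken from \cite[Lemma~2.7]{AGOP}.

\begin{propo}\label{p:strict}
Let $M$ be a pure refinement monoid and let $U$ be compact and open. Then $M_{U} \to G(U)$ is injective, with image $\{ g : \lambda(g) > 0 \text{ for all } \lambda \in S(U) \}$.
\end{propo}

\begin{proof}
Suppose $x+c=y+c$ and $c \leq x$. We claim that $x+c'=y+c'$ for some $c'$ with $2c' \leq c$. A refinement gives $x=e+x_{1}$, $y=e+y_{1}$ and $c=x_{1}+c_{1}=y_{1}+c_{1}$. Since $c_{1} \leq e + x_{1}$, we can write $c_{1}=s+c'$ with $e=e'+s$ and $c' \leq x_{1}$. Then $x+c'=e'+c=y+c'$ and $2c' \leq x_{1}+c_{1}=c$.

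Let $a,b \in M_{U}$ have the same image. By Lemma~\ref{l:monoid}(2), $a=a'+d$ and $b=b'+d$ with $a',b',d \in M_{U}$, and $a'+c=b'+c$ for some $c \leq kd$. Write $c$ as a sum of elements below $a'$ and apply the claim repeatedly to each summand in turn. This gives $c'$ with $a'+c'=b'+c'$ and $(k+1)c' \leq c \leq kd$. Hence $c' \leq d$, and $a=b$.

Elements of $M_{U}$ are clearly strictly positive on $S(U)$. Conversely, let $g=a-b$ be strictly positive, with $a,b \in M_{U}$. The set of $\lambda \in S(U)$ with $\lambda(a)=1$ is compact, so Lemma~\ref{l:monoid}(1) gives $c \in M_{U}$ with $\lambda(b+c)<\lambda(a)$ for all $\lambda$. By \cite[Proposition~2.1]{OPR} this implies $(k+1)(b+c) \leq ka$ for some $k$. So $a=b+c+r$ for some $r$, and $g$ is the image of $c+r \in M_{U}$.
\end{proof}

From now on we regard $M_{U}$ as a subset of $G(U)$.

\section{A Real Rank Zero Theorem}

In this section, we show that real rank zero and the monoid of a $\cZ$-stable $C^{*}$-algebra can be read off from the $K$-theory and traces of its ideals. The permanence properties of $\cZ$-stability in \cite{TW07} are used freely. The idea of the first lemma, a factorization into two nilpotents, is Robert's \cite{Rob16}.

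\begin{lemma}\label{l:invertible}
Let $\fD$ be unital, separable and $\cZ$-stable, and let $f \in \fD$ be a full projection. Every $x \in (1-f)\fD(1-f)$ is a limit of invertible elements of $\fD$.
\end{lemma}

\begin{proof}
There are unital $*$-homomorphisms $\theta_{m} \colon \fD \otimes \cZ \to \fD$ with $\theta_{m}(d \otimes 1) \to d$, so it suffices to treat $x \otimes 1$. Put $q=1-f$, choose $k$ with $[q] \leq k[f]$, and choose $n$ such that $\ell = 1/(n-1)$ satisfies $2\ell<1/k$. Embed $C([0,1])$ unitally in $\cZ$ so that the trace gives Lebesgue measure \cite{Ror04}. Let $g_{1},\dots,g_{n}$ be a partition of unity, with $g_{i}$ supported in an interval of length less than $\ell$ containing $[(i-1)/n,i/n]$. This interval lies in $[0,i\ell)$.

By strict comparison, for $1 \leq i \leq n-2$ there is $z_{i} \in \cZ$ such that $z_{i}^{*}z_{i}=(g_{i}-\eps)_{+}$ and $z_{i}z_{i}^{*}$ lies in the hereditary subalgebra generated by $C_{0}(i\ell,(i+1)\ell)$. Then $z_{i}^{*}z_{j}=0$ for $i \neq j$, and $z_{j}z_{i}=0$ for $j \leq i$. With $g=g_{n-1}+g_{n}$ we have $[q \otimes g] \leq k[f \otimes g] \leq [f \otimes 1]$ in the Cuntz semigroup. So there is $z_{0}=(f \otimes 1)z_{0}$ with $z_{0}^{*}z_{0}=q \otimes (g-\eps)_{+}$.

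Set $z=z_{0}+\sum_{i \geq 1} q \otimes z_{i}$. In a non-zero product of the summands of $z$, the factor $z_{0}$ can only occur first, and the other indices strictly decrease. Hence $z$ is nilpotent, and so is $z(x \otimes 1)$ for the same reason. Nilpotents are limits of invertibles, and $z^{*} \cdot z(x \otimes 1) \to x \otimes 1$ as $\eps \to 0$.
\end{proof}

\begin{lemma}\label{l:projections}
Let $\fD$ be unital, separable, exact and $\cZ$-stable.
\begin{itemize}
\item[(1)] If $a \in \mathsf{M}_{n}(\fD)_{+}$, and $p \in \fD \otimes \K$ is a full projection with $d_{\tau}(a)<\tau(p)$ for all $\tau \in T(\fD)$, then $a \precsim p$.
\item[(2)] If $g \in K_{0}(\fD)$ is strictly positive on $T(\fD)$, then $g$ is the class of a full projection in $\fD \otimes \K$.
\item[(3)] If $K_{0}(\fD)$ has dense image in $\Aff T(\fD)$, then full projections in $\fD \otimes \K$ with the same $K_{0}$-class are equivalent.
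\end{itemize}
\end{lemma}

\begin{proof}
Part (1) is strict comparison \cite{Ror04}, combined with \cite{Ha}.

(2) Write $g=[p]-[q]$ with $p$ full. Since $\fD \cong \fD \otimes \cZ$, there is a full $b \in \fD_{+}$ with $d_{\tau}(b)<\tau(g)$ for all $\tau$, and $(b-\eps)_{+}$ is full for some $\eps>0$. By (1), $q \oplus b \precsim p$. Hence there is $q' \leq p$ with $q' \sim q$ and $(b-\eps)_{+} \precsim p-q'$. Take $p-q'$.

(3) Let $p,q$ be such projections. Density and (2) give a full projection $f$ with $\tau(f)<\tau(p)$ for all $\tau$. By (1), $p \sim p' \oplus f$ and $q \sim q' \oplus f$, and $p' \oplus r \sim q' \oplus r$ for some projection $r$. So there is a partial isometry from $r$ onto a subprojection of $p' \oplus r$ whose complement there is equivalent to $q'$. By Lemma~\ref{l:invertible}, it is a limit of invertibles in the corner with unit $p' \oplus r \oplus f$. Its source and range projections therefore have equivalent complements in this corner, that is, $p' \oplus f \sim q' \oplus f$.
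\end{proof}

For simple unital algebras the next theorem is due to R{\o}rdam \cite{Ror04}, and for purely infinite ones to Pasnicu and R{\o}rdam \cite{PR}. Its second step is modelled on the extension theorem of Brown and Pedersen \cite{BP}.

\begin{theor}\label{t:rr0}
Let $\fA$ be separable, exact, stable, $\cZ$-stable and $K_{0}$-liftable. Suppose that every ideal of $\fA$ is generated by projections, and that $K_{0}(e\fA e)$ has dense image in $\Aff T(e\fA e)$ for every projection $e$. Then $\fA$ has real rank zero.
\end{theor}

\begin{proof}
Call a self-adjoint element of a unital $C^{*}$-algebra \emph{approximable} if it is a limit of invertible self-adjoint elements. This property is unchanged by passing from $a$ to $y^{*}ay$ with $y$ invertible. If $s$ is self-adjoint and invertible, then $a \oplus s$ is approximable if and only if $a$ is: the Schur complement of an invertible self-adjoint matrix close to $a \oplus s$ is invertible and close to $a$.

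Since $\fA$ is an inductive limit of ideals which are stably isomorphic to corners, it suffices to show that every self-adjoint $a$ in a corner $\fD=e\fA e$ is approximable. Fix $\eps>0$.

\emph{Step 1.} Suppose that $af=0$ for a full projection $f \in \fD$. By density and Lemma~\ref{l:projections}, $f=f_{1}+f_{2}$ with both summands full. Choose $\delta>0$ with $\tau(f_{1}) \geq \delta$ on $T(\fD)$. Let $h \colon \R \to [0,1]$ be continuous, $0$ on $(-\infty,0]$ and $1$ on $[\eps,\infty)$. There are full projections $p_{\pm}$ with
\[
\tau(h(\pm a))<\tau(p_{\pm})<\tau(h(\pm a))+\delta/2 \qquad (\tau \in T(\fD)).
\]
Then $\tau(p_{+})+\tau(p_{-})<\tau(e-f_{2})$, so we may take $p_{\pm}$ to be orthogonal subprojections of $e-f_{2}$. Also $(\pm a-\eps)_{+} \precsim p_{\pm}$, so there are $x_{\pm} \in p_{\pm}\fD$ with $x_{\pm}^{*}x_{\pm}=(\pm a-2\eps)_{+}$. The element $x=x_{+}+x_{-}$ lies in $(e-f_{2})\fD(e-f_{2})$, and so is a limit of invertibles by Lemma~\ref{l:invertible}. Hence $x^{*}(2p_{+}-e)x$ is approximable. It is within $2\eps$ of $a$.

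\emph{Step 2.} Let $a$ be arbitrary. Choose continuous functions $h_{1},h_{2} \geq 0$ supported in $[-\eps,\eps]$ with $h_{1}(0)=1$ and $h_{2}h_{1}=h_{1}$. The element $h_{1}(a)$ lies in the Pedersen ideal of the ideal generated by $h_{2}(a)$. So it belongs to the ideal $\fI$ generated by some projection $r$ with $[r] \leq k[h_{2}(a)]$. By density and Lemma~\ref{l:projections}, some full projection $f \in \fI$ satisfies $(k+1)[f] \leq [r]$. The Cuntz semigroup is almost unperforated \cite{Ror04}, so we may take $f$ in the hereditary subalgebra generated by $h_{2}(a)$. Put $q=e-f$ and $b=qaq$. Then $\|a-b\| \leq 2\eps$, and $b$ is invertible in $q\fA q$ modulo $\fI$. It suffices to show that $b \oplus 0_{f}$ is approximable.

By $K_{0}$-liftability, we may add a symmetry to $b$ as a direct summand, enlarging $q$, so that the positive spectral projection of $b$ modulo $\fI$ lifts to a projection $p \leq q$. Multiplying on both sides by an invertible positive lift of $|b+\fI|^{-1/2}$, we may assume that $b=2p-q+c$ with $c \in q\fI q$.

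Consider the Hilbert $\fA$-modules $\cH_{+}=p\fA \oplus \ell^{2}(\fI)$ and $\cH_{-}=(q-p)\fA \oplus \ell^{2}(\fI)$, and the symmetry $s=1 \oplus (-1)$ on their sum. The operator $s+c$ is the direct sum of $b$ and a symmetry. By Kasparov's stabilization theorem, $\cH_{\pm}\fI \cong \ell^{2}(\fI) \cong \ell^{2}(f\fA)$. Hence there are projections $r_{n}$ commuting with $s$, with ranges isomorphic to $(f\fA)^{2n}$, such that $r_{n}cr_{n} \to c$. Now $s+r_{n}cr_{n}$ is the direct sum of a symmetry and an element $b_{n} \in \mathsf{M}_{2n}(f\fA f)$, and $b_{n} \oplus 0_{f}$ is approximable by Step~1. So $(s+c) \oplus 0_{f}$ is approximable, and hence so is $b \oplus 0_{f}$.
\end{proof}

\begin{defin}\label{d:model}
Let $M$ be a pure refinement monoid with spectrum $X$. A \emph{model} for $M$ is a separable, nuclear, stable, $\cZ$-stable, $K_{0}$-liftable, tight $C^{*}$-algebra $\fA$ over $X$, together with isomorphisms $K_{0}(\fA(U)) \cong G(U)$ natural in $U$, such that for every compact open $U$,
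\begin{itemize}
\item[(1)] $\fA(U)$ contains a full projection, and
\item[(2)] the pairing with $K_{0}$ is a bijection from the traces on $\fA(U)$ onto $S(U)$.
\end{itemize}
\end{defin}

\begin{corol}\label{c:model}
A model $\fA$ for $M$ has real rank zero. The map sending a full projection of $\fA(U)$ to its class in $G(U)$ is an isomorphism $V(\fA) \to M$.
\end{corol}

\begin{proof}
Let $e$ be a full projection in $\fA(U)$. The image of $G(U)$ in $\Aff T(e\fA e)$ contains $1$ and separates points. If $a=nb+(n+1)c$ in $M(U)$, then $\|a/n-(b+c)\| \leq \|a\|/n^{2}$ in $\Aff T(e\fA e)$. So by Lemma~\ref{l:monoid}(1) the closure of the image is a vector space, and hence is everything. Theorem~\ref{t:rr0} gives real rank zero. The second claim follows from Lemma~\ref{l:projections} and Proposition~\ref{p:strict}.
\end{proof}

\section{Existence Theorem}\label{s:existence}

In this section, we construct a model for a given pure refinement monoid $M$ with spectrum $X$. The key point is Proposition~\ref{p:dimension}, which covers $M$ by a dimension group with the same ideals.

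\subsection{Resolutions}
A \emph{filtered group} is a countable abelian group $P$ with subgroups $P(U)$, for $U \in \OO(X)$, such that $U \mapsto P(U)$ preserves suprema and finite infima and each $P/P(U)$ is torsion-free. In particular $P(\emptyset)=0$ and $P(X)=P$. A \emph{presentation} of $G$ consists of filtered groups $C_{0},C_{1}$ and exact sequences, natural in $U$,
\[
C_{1}(U) \overset{d}{\longrightarrow} C_{0}(U) \overset{\epsilon_{U}}{\longrightarrow} G(U) \longrightarrow 0 .
\]

\begin{lemma}\label{l:presentation}
If $P$ is a filtered group and $N(U)$ is the kernel of a natural surjection $P(U) \to G(U)$, then $N(\bigcup U_{i})=\sum N(U_{i})$. Moreover, $G$ has a presentation.
\end{lemma}

\begin{proof}
For directed unions the first claim holds because $G$ preserves inductive limits. If $g \in N(U \cup V)$, write $g=g_{1}+g_{2}$ with $g_{1} \in P(U)$ and $g_{2} \in P(V)$. By Lemma~\ref{l:monoid}(4), there is $z \in P(U \cap V)$ with $g_{1}-z \in N(U)$ and $g_{2}+z \in N(V)$.

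Now let $F$ be any functor from $\OO(X)$ to countable abelian groups such that $F(\bigcup U_{i})$ is always the sum of the images of the $F(U_{i})$. We show that $F$ is a quotient of a filtered group. Applying this to $G$ and then to the kernel gives a presentation.

List the pairs $(V_{n},W_{n})$ of compact open sets, each infinitely often. Given a compact open $U_{\varnothing}$ and $g_{\varnothing} \in F(U_{\varnothing})$, define compact open sets $U_{w}$ and elements $g_{w} \in F(U_{w})$, for binary words $w$, so that
\[
U_{w}=U_{w0} \cup U_{w1} \quad\text{and}\quad g_{w}=g_{w0}+g_{w1} \ \text{ in } F(U_{w}).
\]
If $w$ has length $n$ and $U_{w} \subseteq V_{n} \cup W_{n}$, we choose $U_{w0} \subseteq V_{n}$ and $U_{w1} \subseteq W_{n}$. Otherwise we take $U_{w1}=\emptyset$. Let $\Omega$ be the compact space of infinite words all of whose prefixes $w$ have $U_{w} \neq \emptyset$. Let $\Omega(U)$ be the open set of those with a prefix $w$ such that $U_{w} \subseteq U$. The map $U \mapsto \Omega(U)$ preserves finite intersections. It preserves directed unions since the $U_{w}$ are compact, and finite unions by our choices. So $C(U)=C_{c}(\Omega(U),\Z)$ defines a filtered group.

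For $U_{w} \subseteq U$, send the characteristic function of the cylinder of $w$ in $\Omega$ to the image of $g_{w}$ in $F(U)$. If the cylinder is empty, then $U_{ww'}=\emptyset$ for all sufficiently long $w'$, and so $g_{w}=0$. We therefore get well-defined natural homomorphisms $C(U) \to F(U)$, and $g_{\varnothing}$ is in the range. Take the direct sum over all pairs $(U_{\varnothing},g_{\varnothing})$.
\end{proof}

\begin{lemma}\label{l:pullback}
Let $P$ be a filtered group with natural surjections $\epsilon_{U} \colon P(U) \to G(U)$. Then
\[
\widetilde M=\{ (U,g) : U \text{ compact open},\ g \in P(U),\ \epsilon_{U}(g) \in M_{U} \},
\]
with $(U,g)+(V,h)=(U \cup V,g+h)$, is a conical, weakly divisible refinement monoid with spectrum $X$, and $\supp(U,g)=U$.
\end{lemma}

\begin{proof}
For $a=(U,g)$, call $U$ the support of $a$, and write $\gamma(a)=g$ and $\mu(a)=\epsilon_{U}(g) \in M$. The map $\mu$ is a surjective homomorphism. We use three facts.
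\begin{itemize}
\item[(a)] Every decomposition $\mu(a)=m_{1}+m_{2}$ lifts to a decomposition of $a$. Indeed, lift the $m_{i}$ arbitrarily and distribute the error by Lemma~\ref{l:presentation}.
\item[(b)] $u \prec a$ if and only if $\mu(u) \prec \mu(a)$. The complement is $(\supp a,\gamma(a)-\gamma(u))$.
\item[(c)] If $u \prec a_{1}+a_{2}$, then $u=u_{1}+u_{2}$ with $u_{i} \prec a_{i}$. Indeed, write $\mu(u)+c=\mu(a_{1})+\mu(a_{2})$ with $\supp c=\supp(a_{1}+a_{2})$. By Lemma~\ref{l:monoid}(3) and compactness, there is a refinement in which the two entries in the row of $c$ have the supports of $a_{1}$ and $a_{2}$. Now apply (a) and (b).
\end{itemize}
Conicality is clear, and (b) identifies the ideals. For weak divisibility, write $\mu(a)=2b+3c$ as in Lemma~\ref{l:monoid}(1), lift $b$ and $c$, and distribute the error $z$ as $-2z+3z$.

Suppose $a_{1}+a_{2}=b_{1}+b_{2}$, and let $B_{j}=\supp b_{j}$. Refine in $M$ and lift the rows by (a). This gives a matrix with row sums $a_{i}$ and column sums $b_{j}'$, where $\mu(b_{j}')=\mu(b_{j})$. The error
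\[
z=\gamma(b_{1}')-\gamma(b_{1})=\gamma(b_{2})-\gamma(b_{2}')
\]
lies in $P(B_{1}) \cap P(B_{2})$, hence in $P(W)$ for a compact open $W \subseteq B_{1} \cap B_{2}$.

Write $\epsilon_{W}(z)=u_{0}-v_{0}$ with $u_{0},v_{0} \in M(W)$, and $\mu(b_{1})=c+c'+c''$ with all three summands in $M_{B_{1}}$. Since $\epsilon_{B_{1}}(z)=0$, Proposition~\ref{p:strict} gives $u_{0}+c=v_{0}+c$. Refining this and removing the common summand of $u_{0}$ and $v_{0}$, we may assume that $u_{0} \leq c$. Choose $w \in M_{W}$ with $w \leq c'$, let $u$ be a lift of $u_{0}+w$, and let $v=(W,\gamma(u)-z)$, which is a lift of $v_{0}+w$.

We have $u \prec b_{1}'$. By (c), we can move $u$ from the first column to the second, keeping the row sums and the supports of the column sums. The second column sum is then $b_{2}+v$. Since $v \prec b_{2}+v$, we can move $v$ back in the same way. The column sums are now $b_{1}$ and $b_{2}$.
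\end{proof}

By Bratteli and Elliott \cite{BE}, $X$ is the primitive ideal space of an AF-algebra. Tensoring it with $\cQ$ and taking $K_{0}$, we get a countable dimension group $R$ which is a rational vector space and whose order ideals $R(U)$ are indexed by $\OO(X)$.

\begin{propo}\label{p:dimension}
Let $P$ be as in Lemma~\ref{l:pullback}. The group $H=P \oplus R$, with positive cone
\[
H_{+}=\{ (g,r) : r \in R_{+},\ (\supp r,g) \in \widetilde M \},
\]
is a dimension group. Its order ideals are the groups $H(U)=P(U) \oplus R(U)$, and $H_{+}$ is weakly divisible.
\end{propo}

\begin{proof}
The monoid $H_{+}$ consists of the pairs in $\widetilde M \times R_{+}$ with equal supports, and $H_{+} \cap -H_{+}=0$. If $U$ is compact, $x \in H(U)$, and $y \in H_{+}$ has support $U$, then $x+ky \in H_{+}$ for large $k$. So $H$ is directed, with the stated order ideals.

Given an equation $a_{1}+a_{2}=b_{1}+b_{2}$ in $H_{+}$, refine it in $\widetilde M$ and in $R_{+}$. Let $C_{ij}$ and $C_{ij}'$ be the supports of the entries. By Lemma~\ref{l:monoid}(3), $C_{ij} \cup Y=C_{ij}' \cup Y$. By compactness, there is a compact open $W \subseteq Y$ with $C_{ij} \cup W=C_{ij}' \cup W$ for all $i,j$. The same lemma gives refinements with these supports in both monoids, and together they form a refinement in $H_{+}$.

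Suppose $n(g,r) \in H_{+}$. Then $r \geq 0$, and $g \in P(\supp r)$ because $P/P(\supp r)$ is torsion-free. Proposition~\ref{p:strict} now gives $(g,r) \in H_{+}$. So $H$ is an unperforated Riesz group, hence a dimension group \cite{EHS}. Weak divisibility follows from Lemma~\ref{l:monoid}(1) for $\widetilde M$ and the equation $r=2(r/5)+3(r/5)$.
\end{proof}

\subsection{The crossed product}
Fix a presentation of $G$. Let
\[
P=C_{0}[t,t^{-1}] \oplus \bigoplus_{n \geq 0} C_{1}, \qquad \epsilon_{U}(x,y)=\epsilon_{U}(x(1)),
\]
with the coordinatewise filtration, and form $H=P \oplus R$. Define $\sigma \colon H \to H$ by
\begin{equation}\label{e:sigma}
(1-\sigma)\bigl(x,(y_{0},y_{1},\dots),r\bigr)=\bigl((1-t)x+dy_{0},\,(y_{1},y_{2},\dots),\,-r\bigr).
\end{equation}
The map $\sigma$ is triangular. Its diagonal entries are $t$, the identity minus a locally nilpotent map, and $2$. So it restricts to an automorphism of each $H(U)$. Extend $\epsilon_{U}$ by zero on $R(U)$. From \eqref{e:sigma} we read off the exact sequence
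\begin{equation}\label{e:coker}
H(U) \xrightarrow{\ 1-\sigma\ } H(U) \xrightarrow{\ \epsilon_{U}\ } G(U) \longrightarrow 0 .
\end{equation}
In particular $\epsilon_{U}\sigma=\epsilon_{U}$, so $\sigma$ is an order automorphism.

Let $\fB_{0}$ be the stable AF-algebra with dimension group $H$, and let $\beta_{0}$ be an automorphism inducing $\sigma$. As $H_{+}$ is weakly divisible, the unital corners of $\fB_{0}$ are approximately divisible, so $\fB_{0}$ is $\cZ$-stable \cite{TW08}. Hence
\[
\fB=\fB_{0} \otimes \cZ \otimes \cZ^{\otimes \Z}
\]
is again an AF-algebra with dimension group $H$. Let $\beta=\beta_{0} \otimes \id \otimes \alpha$, where $\alpha$ is the shift, and let $\Phi \colon \fB \rtimes_{\beta} \Z \to \fB$ be the canonical expectation.

\begin{lemma}\label{l:average}
For $x \in \fB \rtimes_{\beta} \Z$, the element $\Phi(x)$ lies in the closed convex hull of the elements $uxu^{*}$, with $u$ a unitary in $\cZ^{\otimes \Z}$.
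\end{lemma}

\begin{proof}
Some average $y=\frac1n\sum u_{i} \otimes u_{i}^{*}$, with $u_{i} \in \cZ$ unitary, has norm less than $1$. Otherwise, taking $u_{1}=1$ and using weak$^{*}$ compactness, we find a representation of $\cZ \otimes \cZ$ with a unit vector $\xi$ fixed by every $u \otimes u^{*}$. Then $(a \otimes 1)\xi=(1 \otimes a)\xi$ for all $a$, so $\cZ \otimes 1$ acts commutatively on $(\cZ \otimes 1)\xi$, which is impossible.

We may assume that $x=\sum_{|k| \leq K} b_{k}v^{k}$, where $v$ implements $\beta$ and the $b_{k}$ involve finitely many tensor factors. Choose $m$ further factors at distance greater than $2K$ from these and from each other. Average over the unitaries $u$ which are equal to some $u_{i}$ in each chosen factor. Since $ub_{k}v^{k}u^{*}=b_{k}u\alpha^{k}(u)^{*}v^{k}$, the term with $k=0$ is unchanged, and each other term acquires norm at most $\|b_{k}\|\,\|y\|^{m}$.
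\end{proof}

\begin{propo}\label{p:crossed}
The algebra $\fA=\fB \rtimes_{\beta} \Z$ is a model for $M$ with UCT ideals. The inclusion $\fB \to \fA$ induces the maps $\epsilon_{U}$ on $K_{0}$.
\end{propo}

\begin{proof}
Clearly $\fA$ is separable, nuclear, stable and $\cZ$-stable. Every ideal of $\fB$ is invariant, and we put $\fA(U)=\fB(U) \rtimes \Z$. This ideal satisfies the UCT, and for compact $U$ it has a full projection $e \in \fB_{0}(U)$. If $\fJ$ is an ideal of $\fA$ with $\fJ \cap \fB=\fB(U)$, then $\Phi(\fJ) \subseteq \fB(U)$ by Lemma~\ref{l:average}. The expectation on $\fA/\fA(U)$ is faithful, so $\fJ=\fA(U)$. Thus $\fA$ is tight.

The Pimsner--Voiculescu sequence and \eqref{e:coker} give $K_{0}(\fA(U)) \cong G(U)$. The same sequence shows that $H(V) \to K_{0}(\fA(V)/\fA(U))$ is onto for $U \subseteq V$, so $\fA$ is $K_{0}$-liftable. By Lemma~\ref{l:average}, every tracial state on $e\fA e$ factors through $\Phi$. So the traces on $\fA(U)$ correspond to the invariant traces on $\fB(U)$, that is, to the non-zero, positive, $\sigma$-invariant homomorphisms $H(U) \to \R$. Since $\epsilon_{U}$ maps $H(U)_{+}$ onto the image of $M(U)$, \eqref{e:coker} identifies these with $S(U)$.
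\end{proof}

We have now proved our first main result.

\begin{theor}\label{t:monoid}
For a monoid $M$, the following are equivalent.
\begin{itemize}
\item[(1)] $M$ is a countable, conical, almost unperforated, weakly divisible refinement monoid.
\item[(2)] $M \cong V(\fA)$ for a separable, $\cZ$-stable $C^{*}$-algebra $\fA$ of real rank zero.
\item[(3)] $M \cong V(\fA)$ for a separable, nuclear, $\cZ$-stable $C^{*}$-algebra $\fA$ of real rank zero, which has UCT ideals and is a crossed product of an AF-algebra by $\Z$.
\end{itemize}
\end{theor}

\begin{proof}
Proposition~\ref{p:crossed} and Corollary~\ref{c:model} show that (1) implies (3), and (3) implies (2). If (2) holds, then $V(\fA)$ is a countable, conical refinement monoid \cite{Zh, AGOP}, and it is almost unperforated by \cite{Ror04}. Since $\fA$ has no elementary subquotients, $V(\fA)$ is weakly divisible by \cite{PeR}.
\end{proof}

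\section{A Rational Universal Coefficient Theorem}

In this section, we map a given purely infinite algebra, in $\kk(X)$, to an algebra with the traces that we want. We keep the monoid $M$ and its spectrum $X$.

\begin{defin}\label{d:compatible}
A $C^{*}$-algebra $\fL$ over $X$ is \emph{compatible} with $M$ if it is separable, nuclear, stable, $\Oi$-stable and tight, has real rank zero and UCT ideals, and is equipped with isomorphisms $K_{0}(\fL(U)) \cong G(U)$ natural in $U$.
\end{defin}

\begin{propo}\label{p:uct}
Let $\fN$ and $\fB$ be separable, nuclear $C^{*}$-algebras over $X$ with UCT ideals. Suppose that, for both algebras and all open $U \subseteq V$, the subquotient over $V \setminus U$ has trivial $K_{1}$-group and uniquely divisible $K_{0}$-group. Then $E(X;\fN,\fB)$ is isomorphic, via $K_{0}$, to the group of natural families of homomorphisms $K_{0}(\fN(U)) \to K_{0}(\fB(U))$.
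\end{propo}

\begin{proof}
By the six-term and Mayer--Vietoris sequences, the groups $K_{0}(\fN(U))$ form a filtered group, and likewise for $\fB$.

Suppose first that $X$ is finite, and let $U_{x}$ be the smallest open set containing $x$. Choose a complement $V_{x}$ of $K_{0}(\fN(U_{x} \setminus \{x\}))$ in $K_{0}(\fN(U_{x}))$. Induction on the size of $U$ gives $K_{0}(\fN(U))=\bigoplus_{x \in U} V_{x}$. Let $\fF_{x}$ be an AF-algebra with $K_{0}$-group $V_{x}$, and let $i_{x}(\fF_{x})$ be this algebra placed over the point $x$. We have $E_{*}(X;i_{x}(\fF_{x}),\fD) \cong E_{*}(\fF_{x},\fD(U_{x}))$ for every $\fD$ \cite[Section~4]{DM}. By the UCT and (K1), $\fN$ is therefore $E(X)$-equivalent to $\bigoplus_{x} i_{x}(\fF_{x})$, and
\[
E_{*}(X;\fN,\fB) \cong \prod_{x} \Hom\bigl(V_{x},K_{*}(\fB(U_{x}))\bigr).
\]
This proves the claim for finite $X$, and shows that $E_{1}(X;\fN,\fB)=0$ in that case.

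In general, enumerate a base of $X$, and let $X_{n}$ be the finite $T_{0}$-quotient defined by its first $n$ members. By \cite[Theorem~3.2]{DM}, the sequence
\[
0 \to {\varprojlim}^{1} E_{1}(X_{n};\fN,\fB) \to E(X;\fN,\fB) \to \varprojlim E(X_{n};\fN,\fB) \to 0
\]
is exact. The left term vanishes. The right term consists of the homomorphisms $K_{0}(\fN) \to K_{0}(\fB)$ which preserve the filtrations.
\end{proof}

Let $M_{\Q}$ be the inductive limit of $M \xrightarrow{2} M \xrightarrow{3} M \xrightarrow{4} \cdots$. It is a pure refinement monoid with spectrum $X$, with groups $G(U) \otimes \Q$, and with the same sets $S(U)$ as $M$.

\begin{corol}\label{c:psi}
Let $\fL$ be compatible with $M$. There are a model $\fD$ for $M_{\Q}$ and a class $\psi \in \kk(X;\fL,\fD)$ inducing the canonical maps $G(U) \to G(U) \otimes \Q$.
\end{corol}

\begin{proof}
Let $\fB$ and $H$ be as in Section~\ref{s:existence}. By Lemma~\ref{l:projections}, $V(\fL)$ is the disjoint union of the groups $G(U)$ for compact $U$. So the maps $\epsilon_{U}$ give a homomorphism $V(\fB)=H_{+} \to V(\fL)$ preserving supports. As $\fB$ is AF and $\fL$ is stable, it lifts to an $X$-equivariant $*$-homomorphism $\phi \colon \fB \to \fL$. Let $\fN$ be the mapping cone and $\nu \colon \fN \to \fB$ the canonical map. Since $\fL$ is $K_{0}$-liftable, $\phi$ is surjective on $K_{0}$ of every subquotient. So the subquotients of $\fN$ over $X$ have trivial $K_{1}$, and
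\[
C_{1}=K_{0}(\fN \otimes \cQ), \qquad C_{0}=K_{0}(\fB \otimes \cQ), \qquad d=K_{0}(\nu \otimes \id)
\]
is a presentation of $G \otimes \Q$.

Apply Proposition~\ref{p:crossed} to $M_{\Q}$ and this presentation. We obtain a model $\fD=\fB' \rtimes_{\beta'} \Z$ with inclusion $i \colon \fB' \to \fD$. By Proposition~\ref{p:uct}, there are $f_{0} \in E(X;\fB \otimes \cQ,\fB')$ and $f_{1} \in E(X;\fN \otimes \cQ,\fB')$ inducing the inclusions of $C_{0}$ and $C_{1}$ into $K_{0}(\fB')$ as the coordinates with index $0$. The same proposition and \eqref{e:sigma} give $f_{0} \circ (\nu \otimes \id)=(1-\beta') \circ f_{1}$. Since $i \circ \beta'$ is unitarily equivalent to $i$, we have $i \circ f_{0} \circ (\nu \otimes \id)=0$. By (K1), $i \circ f_{0}=\psi' \circ (\phi \otimes \id)$ for some $\psi' \in E(X;\fL \otimes \cQ,\fD)$. As $\phi$ is surjective on $K_{0}$ of each ideal, $\psi'$ induces the identity on $G(U) \otimes \Q$. Compose with $\fL \to \fL \otimes \cQ$ and use (K2).
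\end{proof}

\section{Realization of ideal-related $\kk$-theory}

In this section, we build a model for $M$ in the $\kk(X)$-class of a compatible algebra $\fL$. Let $\fD$ and $\psi$ be as in Corollary~\ref{c:psi}. We first find an extension with the $K$-theory of $\fL$ and the traces of $\fD$, and then make it tight.

\subsection{An extension with prescribed traces}
The Razak--Jacelon algebra $\cW$ is simple, nuclear, $\cZ$-stable and $\kk$-contractible, and its traces are the multiples of a tracial state $\tau_{\cW}$ \cite{Ja}. It embeds in $\cZ$ \cite{Rob12}, and its corona algebra is purely infinite and simple \cite{Li, LiNg}. Take the preimage in $\cM(\cW)$ of a unital copy of $\Oi$ in the corona algebra, and tensor it with $\cZ$. This gives a unital essential extension
\[
0 \to \cW \to \fE \to \Oi \to 0
\]
and, through the factor $\cZ$, an embedding $\omega \colon \cW \to \fE$ which stays injective in $\Oi$. The trace $\tau_{\cW}$ extends to a tracial state $\tau_{\fE}$, and $\tau_{\fE} \circ \omega=c_{0}\tau_{\cW}$ for some $c_{0} \leq 1$.

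Put $\fC=\fD \otimes \cW$, which is $\kk(X)$-contractible. We regard $\fD \otimes \fE$ as a subalgebra of $\cM(\fC)$, and write $\pi \colon \cM(\fC) \to \cM(\fC)/\fC$ for the quotient map. Thus $\pi(\fD \otimes \fE)=\fD \otimes \Oi$. By (K3), $\psi$ is represented by an $X$-full embedding $j \colon \fL \to \fD \otimes \Oi$. Define
\[
\fF=\pi^{-1}(j(\fL)), \qquad \fF(U)=\fF \cap (\fD(U) \otimes \fE).
\]
There are exact sequences $0 \to \fC(U) \to \fF(U) \to \fL(U) \to 0$. So $\fF$ is a separable, nuclear $C^{*}$-algebra over $X$ with UCT ideals, and $\fF \to \fL$ is an $E(X)$-equivalence. We use it to identify $K_{0}(\fF(U))$ with $G(U)$. Since $(\fD/\fD(U)) \otimes \cW$ is essential in $(\fD/\fD(U)) \otimes \fE$,
\begin{equation}\label{e:essential}
\fF(U)=\{ a \in \fF : a\fC \subseteq \fC(U) \}.
\end{equation}

\begin{lemma}\label{l:extension}
The algebra $\fF$ satisfies conditions (1) and (2) of Definition~\ref{d:model}. For compact $U$, the traces on $\fF(U)$ are the restrictions of $\tau \otimes \tau_{\fE}$, where $\tau$ is a trace on $\fD(U)$.
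\end{lemma}

\begin{proof}
Let $m \in M_{U}$, and choose full projections $l \in \fL(U)$ and $p \in \fD(U)$ with classes $m$ and $m \otimes 1$. By Lemma~\ref{l:projections}(3), $j(l) \sim p \otimes 1$. By stability, these projections are conjugate by a unitary homotopic to $1$ in the unitization of $\fD(U) \otimes \Oi$. Lifting this unitary, we get a lift $e \in \fF(U)$ of $j(l)$ which is conjugate to $p \otimes 1_{\fE}$. Then $e$ is full in $\fF(U)$, and $e\fC e \cong p\fD p \otimes \cW$. The quotient $l\fL l$ has no tracial states, so every tracial state on $e\fF e$ is determined by its restriction to $e\fC e$. This gives the description of the traces.

The maps $\fD(U) \to \fD(U) \otimes \fE \to \fD(U) \otimes \Oi$ are isomorphisms on $K_{0}$. So $(\tau \otimes \tau_{\fE})(g)=\tau(\psi_{*}g)$ for $g \in G(U)$. Condition (2) for $\fF$ now follows from condition (2) for $\fD$.
\end{proof}

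A \emph{frame} of a Hilbert module is a sequence $(\xi_{i})$ with $\sum \xi_{i}\langle \xi_{i},\eta \rangle=\eta$ for all $\eta$. Countably generated modules have frames. For a trace $\rho$ on the coefficients, $\operatorname{Tr}_{\rho}(x)=\sum \rho(\langle \xi_{i},x\xi_{i} \rangle)$ is a tracial weight on the adjointable operators, and it does not depend on the frame.

\begin{lemma}\label{l:correspondence}
There is a countably generated $C^{*}$-correspondence $\cH_{0}$ over $\fF$ with the following properties.
\begin{itemize}
\item[(1)] For $a \in \fF$ there is a smallest open set $U_{a}$ with $a \in \fF(U_{a})$, and $\langle \cH_{0},a\cH_{0} \rangle$ generates the ideal $\fF(U_{a})$.
\item[(2)] If $e$ is a full projection in $\fF(U)$ and $\rho$ is a trace on $\fF(U)$, then $\operatorname{Tr}_{\rho}=c_{0}\rho$ on $e\fF e$, acting on $e\cH_{0}$.
\end{itemize}
\end{lemma}

\begin{proof}
By (K3), there is an $X$-full $*$-homomorphism $\iota_{0} \colon \fC \to \fL$, and $j \circ \iota_{0}$ is asymptotically unitarily equivalent to $\pi \circ (\id \otimes \omega)$, since both are $X$-full with class zero. Asymptotically unitarily equivalent $*$-homomorphisms from a separable algebra into the corona algebra of a separable algebra are unitarily equivalent \cite[Proposition~1.4]{PW}. Let $w \in \cM(\fC)/\fC$ conjugate the second map to the first, and lift $w \oplus w^{*}$ to a unitary $u \in \mathsf{M}_{2}(\cM(\fC))$. Then
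\[
\iota(x)=u\bigl((\id \otimes \omega)(x) \oplus 0\bigr)u^{*}
\]
defines a $*$-homomorphism $\fC \to \mathsf{M}_{2}(\fF)$ lifting $j\iota_{0} \oplus 0$. Let $\cH_{0}$ be the closure of $\iota(\fC)(\fF \oplus \fF)$. The action of $\fC$ on $\cH_{0}$ is non-degenerate, so it extends to $\fF \subseteq \cM(\fC)$.

(1) The ideal generated by $\iota(\fC(U))$ lies in $\mathsf{M}_{2}(\fF(U))$ by \eqref{e:essential}. It contains $\mathsf{M}_{2}(\fC(U))$ because $\omega(\cW)\cW \neq 0$, and it maps onto $\mathsf{M}_{2}(\fL(U))$ because $\iota_{0}$ is $X$-full. So it equals $\mathsf{M}_{2}(\fF(U))$. Now let $\fC(U_{a})$ be the closed span of $\fC a\fC$, and use \eqref{e:essential} again.

(2) Write $\rho=\tau \otimes \tau_{\fE}$, and let $(h_{n})$ be an increasing approximate identity of $\fC(U)$. The formula $\rho(x)=\sup_{n}(\tau \otimes \tau_{\cW})(x^{1/2}h_{n}x^{1/2})$ extends $\rho$ to a tracial weight on $\cM(\fC)$. Conjugation by $u$ does not change its values, so
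\[
\operatorname{Tr}_{\rho}(x)=(\rho \otimes \operatorname{Tr}_{2})(\iota(x))=c_{0}\rho(x) \qquad (x \in (e\fC e)_{+}).
\]
For $a \in (e\fF e)_{+}$, apply this to $a^{1/2}h_{n}a^{1/2}$, which increases strictly to $a$.
\end{proof}

\subsection{Passing to a tight algebra}
Toeplitz--Pimsner algebras of correspondences with infinite multiplicity were used to control ideals by Kumjian \cite{Ku} and by Harnisch and Kirchberg \cite{HK}. Their algebras have no traces. We keep the traces by giving the infinitely many copies summable weights.

Choose non-zero $b_{n} \in \cZ_{+}$ with $c_{1}=\sum d_{\tau}(b_{n})<1$. Fix an isomorphism $\cZ \otimes \cZ \cong \cZ$, and regard $\mathcal{Y}_{n}=\cZ \otimes \overline{b_{n}\cZ}$ as a correspondence over $\cZ$, with left action on the first factor. Put
\[
\fG=\fF \otimes \cZ, \qquad \cH_{n}=\cH_{0} \otimes \mathcal{Y}_{n}, \qquad \cH=\bigoplus_{n \geq 1} \cH_{n}.
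\]
Let $\fT=\mathcal{T}(\cH)$ be the Toeplitz--Pimsner algebra. It is generated by $\fG$ and the creation operators $T_{\xi}$ on the Fock module $\bigoplus_{k \geq 0} \cH^{\otimes k}$. It is nuclear, and universal for representations of $\cH$ \cite{Pi, Ka}. Let $\fT(U)$ be the ideal generated by $\fG(U)=\fF(U) \otimes \cZ$.

\begin{lemma}\label{l:tight}
The algebra $\fT$ is tight over $X$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:correspondence}(1), $\fG(U)\cH \subseteq \cH\fG(U)$, and $\fG/\fG(U)$ acts faithfully on each $\cH_{n}/\cH_{n}\fG(U)$. The universal property gives $\fT/\fT(U) \cong \mathcal{T}(\cH/\cH\fG(U))$. In particular $\fT(U) \cap \fG=\fG(U)$.

Let $\fJ$ be an ideal of $\fT$, and write $\fJ \cap \fG=\fI \otimes \cZ$. Since $T_{\xi}^{*}xT_{\eta}=\langle \xi,x\eta \rangle$ for $x \in \fG$, Lemma~\ref{l:correspondence}(1) shows that $\fF(U_{a}) \subseteq \fI$ for all $a \in \fI$. So $\fJ \cap \fG=\fG(U)$, where $U$ is the union of these sets $U_{a}$.

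Let $\Psi \colon \fT \to \fG$ be the compression to $\cH^{\otimes 0}$. For $x \in \fT$,
\[
\sup \bigl\{ \|T_{\xi}^{*}xT_{\eta}-\langle \xi,\Psi(x)\eta \rangle\| : \xi,\eta \in \cH_{n},\ \|\xi\|,\|\eta\| \leq 1 \bigr\} \to 0 \qquad (n \to \infty).
\]
Indeed, the supremum is eventually zero when $x$ is a monomial involving finitely many summands of $\cH$. If $x \in \fJ$, it follows from faithfulness that $\Psi(x) \in \fG(U)$. Applying this to $T_{\mu}^{*}xT_{\nu}$, for vectors $\mu,\nu$ in tensor powers of $\cH$, shows that $x$ acts as zero on the Fock module of $\cH/\cH\fG(U)$. Hence $\fJ=\fT(U)$.
\end{proof}

The computation of traces in the next lemma follows the method of Laca and Neshveyev \cite{LN}.

\begin{lemma}\label{l:toeplitz}
The algebra $\fT$ has UCT ideals, and $\fG \to \fT$ is an $E(X)$-equivalence. For compact $U$, every trace on $\fG(U)$ extends uniquely to $\fT(U)$.
\end{lemma}

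\begin{proof}
Let $U$ be compact, let $e \in \fF(U) \otimes 1$ be a full projection, and put $\mathcal{Y}=e\cH e$. Since $e\cH \subseteq \cH\fG(U)$, the module $e\cH$ is generated by $\mathcal{Y}$, and so $e\cH^{\otimes k}$ is generated by $\mathcal{Y}^{\otimes k}$. Thus $e\fT e$ is generated by $e\fG e$ and $\mathcal{Y}$, and it acts faithfully on the Fock module of $\mathcal{Y}$. That is, $e\fT e \cong \mathcal{T}(\mathcal{Y})$. By Lemma~\ref{l:correspondence}(1), $\mathcal{Y}$ is full with faithful left action, so $e\fG e \to e\fT e$ is a $\kk$-equivalence \cite[Theorem~4.4]{Pi}. Every open set is an increasing union of compact open sets, so the first two claims follow from (K1).

Let $(\xi_{i})$ be a frame of $\mathcal{Y}$, and so of $e\cH$. The tensors $\xi_{w}$, for words $w$ of length $k$, form a frame of $\mathcal{Y}^{\otimes k}$. Put $c=c_{0}c_{1}<1$. For every tracial state $\rho$ on $e\fG e$, Lemma~\ref{l:correspondence}(2) and induction give
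\[
\sum_{|w|=k} \rho(\langle \xi_{w},a\xi_{w} \rangle)=c^{k}\rho(a) \qquad (a \in e\fG e).
\]
Hence $(1-c)\operatorname{Tr}_{\rho}$, computed on the Fock module of $\mathcal{Y}$, is a tracial state on $e\fT e$ extending $\rho$.

Let $\tau$ be any tracial state on $e\fT e$. In the von Neumann algebra of its GNS representation, the projections $P_{k}=\sum_{|w|=k} T_{\xi_{w}}T_{\xi_{w}}^{*}$ decrease, commute with $e\fG e$, and satisfy $T_{\xi}P_{k}=P_{k+1}T_{\xi}$. They tend to zero because $\tau(P_{k})=c^{k}$. So the unitaries $\sum_{k} z^{k}(P_{k}-P_{k+1})$, for $|z|=1$, implement the gauge action, and $\tau$ is gauge invariant. Therefore $\tau(T_{\mu}T_{\nu}^{*})$ is $\tau(\langle \nu,\mu \rangle)$ when $\mu$ and $\nu$ have the same degree, and is zero otherwise. So $\tau$ is determined by its restriction to $e\fG e$.
\end{proof}

We can now describe the joint range of the monoid and the ideal-related $\kk$-class.

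\begin{theor}\label{t:main}
Let $M$ be a pure refinement monoid with spectrum $X$, and let $\fL$ be compatible with $M$. There is a separable, nuclear, stable, $\cZ$-stable, tight $C^{*}$-algebra $\fA$ over $X$, with real rank zero and UCT ideals, such that
\[
V(\fA) \cong M \qquad \text{and} \qquad \fA \otimes \Oi \cong \fL .
\]
Both isomorphisms are over $X$, and they induce the same maps $K_{0}(\fA(U)) \to G(U)$.

Conversely, for every algebra $\fA$ with the listed properties, $V(\fA)$ is a pure refinement monoid and $\fA \otimes \Oi$ is compatible with it.
\end{theor}

\begin{proof}
Let $\fA=\fT \otimes \cZ \otimes \K$. It is tight by Lemma~\ref{l:tight}. By Lemma~\ref{l:toeplitz}, it has UCT ideals and the maps $\fL \leftarrow \fF \to \fA$ are $E(X)$-equivalences. In particular $\fA$ is $K_{0}$-liftable. By Lemmas~\ref{l:extension} and~\ref{l:toeplitz}, $\fA$ is a model for $M$. So Corollary~\ref{c:model} gives real rank zero and $V(\fA) \cong M$. By (K2) and (K3), the $E(X)$-equivalence lifts to an isomorphism $\fA \otimes \Oi \cong \fL$.

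For the converse, use Theorem~\ref{t:monoid} for the monoid, and Theorem~\ref{t:rr0} to see that $\fA \otimes \Oi$ has real rank zero.
\end{proof}

If $M$ has an order unit $u$, the corner of $\fA$ given by a projection of class $u$ is a unital algebra realizing $(M,u)$.

\section{Applications to exchange rings and continuous fields}

In this section, we apply the two main theorems to the realization problem and to Hausdorff primitive ideal spaces. For a monoid $M$, let $M[1/n]$ be the inductive limit of copies of $M$ under multiplication by $n$.

\begin{corol}\label{c:invert}
Let $M$ be any countable, conical refinement monoid, and let $n \geq 2$. Then $M[1/n] \cong V(\fA)$ for a separable, nuclear $C^{*}$-algebra $\fA$ of real rank zero. In particular, $M[1/n]$ is the monoid of an exchange ring.
\end{corol}

\begin{proof}
The monoid $M[1/n]$ is a countable, conical refinement monoid on which multiplication by $n$ is bijective. So it is weakly divisible. If $(k+1)a \leq kb$, then $ma \leq mb$ for $m=k$ and $m=k+1$, and hence for all large $m$. Taking $m$ to be a power of $n$ gives $a \leq b$. Now apply Theorem~\ref{t:monoid}.
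\end{proof}

Let $X$ be a totally disconnected, compact, metrizable space. The invariant used in \cite[Section~7]{GR}, where $X=\N \cup \{\infty\}$, is the $C(X,\Z)$-module $K_{*}(\fA)$ together with the order on the $K_{0}$-group of each fiber. Our last result gives its range.

\begin{corol}\label{c:fields}
Let $G_{0}$ and $G_{1}$ be countable $C(X,\Z)$-modules. For each $x \in X$, let $S_{x}$ be a non-empty subsemigroup generating the stalk $G_{0,x}$, such that $S_{x}$ with a new zero adjoined is a simple pure refinement monoid. The following are equivalent.
\begin{itemize}
\item[(1)] There is a separable, nuclear, stable, $\cZ$-stable, tight $C^{*}$-algebra over $X$ of real rank zero with $K$-theory $(G_{0},G_{1})$, such that $S_{x}$ is the set of classes of non-zero projections in the fiber at $x$.
\item[(2)] The set $\{ x : g_{x} \in S_{x} \}$ is open for every $g \in G_{0}$.
\end{itemize}
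\end{corol}

\begin{proof}
A non-zero projection in a fiber lifts to a projection which is non-zero in all nearby fibers. So (1) implies (2).

Assume (2). Let $M$ consist of the pairs $(U,g)$ with $U$ clopen, $g \in 1_{U}G_{0}$, and $g_{x} \in S_{x}$ for all $x \in U$. This is the monoid of sections of a sheaf with stalks $\{0\} \sqcup S_{x}$. Finitely many equations between sections which hold at a point also hold on a clopen neighborhood. By compactness, $M$ is therefore a pure refinement monoid with spectrum $X$, and $G(U)=1_{U}G_{0}$ for clopen $U$.

Choose successively finer clopen partitions $\mathcal{P}_{n}$ which generate the topology. For $U \in \mathcal{P}_{n}$, let $\fL_{U}$ be a stable UCT Kirchberg algebra with $K$-theory $1_{U}G_{*}$. For $V \in \mathcal{P}_{n+1}$ contained in $U$, choose an embedding $\fL_{U} \to \fL_{V}$ inducing multiplication by $1_{V}$. The inductive limit of the algebras $\bigoplus_{U \in \mathcal{P}_{n}} C(U,\fL_{U})$ has $K$-theory $G_{*}$ and is compatible with $M$. Apply Theorem~\ref{t:main}.
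\end{proof}

Weak divisibility, which corresponds to the absence of elementary subquotients, cannot simply be dropped. The monoid $\langle p,a \mid p+a=p \rangle$ of the Toeplitz algebra is an unperforated, conical refinement monoid. A separable $C^{*}$-algebra of real rank zero with this monoid would be an extension of two elementary algebras, hence AF, although the monoid is not cancellative. We do not determine the range when elementary subquotients are present, or when $V(\fA)$ fails to be almost unperforated.

\begin{thebibliography}{99}

\bibitem{ABP} P.~Ara, J.~Bosa, and E.~Pardo, \emph{The realization problem for finitely generated refinement monoids}, Selecta Math. \textbf{26} (2020).

\bibitem{AG} P.~Ara and K.~R. Goodearl, \emph{The realization problem for some wild monoids and the Atiyah problem}, Trans. Amer. Math. Soc. \textbf{369} (2017).

\bibitem{AGOP} P.~Ara, K.~R. Goodearl, K.~C. O'Meara, and E.~Pardo, \emph{Separative cancellation for projective modules over exchange rings}, Israel J. Math. \textbf{105} (1998).

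\bibitem{AMP} P.~Ara, M.~A. Moreno, and E.~Pardo, \emph{Nonstable $K$-theory for graph algebras}, Algebr. Represent. Theory \textbf{10} (2007).

\bibitem{ABK} S.~Arklint, R.~Bentmann, and T.~Katsura, \emph{The $K$-theoretical range of Cuntz--Krieger algebras}, J. Funct. Anal. \textbf{266} (2014).

\bibitem{BM} R.~Bentmann and R.~Meyer, \emph{Correspondences between graph $C^{*}$-algebras}, arXiv:2404.06596.

\bibitem{BE} O.~Bratteli and G.~A. Elliott, \emph{Structure spaces of approximately finite-dimensional $C^{*}$-algebras, II}, J. Funct. Anal. \textbf{30} (1978).

\bibitem{BP} L.~G. Brown and G.~K. Pedersen, \emph{$C^{*}$-algebras of real rank zero}, J. Funct. Anal. \textbf{99} (1991).

\bibitem{DM} M.~Dadarlat and R.~Meyer, \emph{$E$-theory for $C^{*}$-algebras over topological spaces}, J. Funct. Anal. \textbf{263} (2012).

\bibitem{EHS} E.~G. Effros, D.~E. Handelman, and C.-L. Shen, \emph{Dimension groups and their affine representations}, Amer. J. Math. \textbf{102} (1980).

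\bibitem{EKTW} S.~Eilers, T.~Katsura, M.~Tomforde, and J.~West, \emph{The ranges of $K$-theoretic invariants for nonsimple graph algebras}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\bibitem{ERRS} S.~Eilers, G.~Restorff, E.~Ruiz, and A.~P.~W. S{\o}rensen, \emph{The complete classification of unital graph $C^{*}$-algebras: geometric and strong}, Duke Math. J. \textbf{170} (2021).

\bibitem{EG} G.~A. Elliott and G.~Gong, \emph{On the classification of $C^{*}$-algebras of real rank zero, II}, Ann. of Math. \textbf{144} (1996).

\bibitem{ER} G.~A. Elliott and M.~R{\o}rdam, \emph{Classification of certain infinite simple $C^{*}$-algebras, II}, Comment. Math. Helv. \textbf{70} (1995).

\bibitem{Ga22} J.~Gabe, \emph{Lifting theorems for completely positive maps}, J. Noncommut. Geom. \textbf{16} (2022).

\bibitem{Ga24} J.~Gabe, \emph{Classification of $\mathcal{O}_{\infty}$-stable $C^{*}$-algebras}, Mem. Amer. Math. Soc. \textbf{293} (2024).

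\bibitem{GR} J.~Gabe and E.~Ruiz, \emph{Classification of tight $C^{*}$-algebras over the one-point compactification of $\mathbb{N}$}, arXiv:1311.2821.

\bibitem{Go} K.~R. Goodearl, \emph{Von Neumann regular rings and direct sum decomposition problems}, Abelian groups and modules (Padova, 1994), Kluwer, 1995.

\bibitem{GPW} K.~R. Goodearl, E.~Pardo, and F.~Wehrung, \emph{Semilattices of groups and inductive limits of Cuntz algebras}, J. Reine Angew. Math. \textbf{588} (2005).

\bibitem{Ha} U.~Haagerup, \emph{Quasitraces on exact $C^{*}$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{36} (2014).

\bibitem{HK} H.~Harnisch and E.~Kirchberg, \emph{The inverse problem for primitive ideal spaces}, arXiv:2401.05917.

\bibitem{Ja} B.~Jacelon, \emph{A simple, monotracial, stably projectionless $C^{*}$-algebra}, J. Lond. Math. Soc. \textbf{87} (2013).

\bibitem{Ka} T.~Katsura, \emph{On $C^{*}$-algebras associated with $C^{*}$-correspondences}, J. Funct. Anal. \textbf{217} (2004).

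\bibitem{Ki} E.~Kirchberg, \emph{Das nicht-kommutative Michael-Auswahlprinzip und die Klassifikation nicht-einfacher Algebren}, $C^{*}$-algebras (M\"unster, 1999), Springer, 2000.

\bibitem{Ku} A.~Kumjian, \emph{On certain Cuntz--Pimsner algebras}, Pacific J. Math. \textbf{217} (2004).

\bibitem{LN} M.~Laca and S.~Neshveyev, \emph{KMS states of quasi-free dynamics on Pimsner algebras}, J. Funct. Anal. \textbf{211} (2004).

\bibitem{Li} H.~Lin, \emph{Simple corona $C^{*}$-algebras}, Proc. Amer. Math. Soc. \textbf{132} (2004).

\bibitem{LiNg} H.~Lin and P.~W. Ng, \emph{Extensions of $C^{*}$-algebras by a small ideal}, Int. Math. Res. Not. (2023).

\bibitem{OPR} E.~Ortega, F.~Perera, and M.~R{\o}rdam, \emph{The corona factorization property, stability, and the Cuntz semigroup of a $C^{*}$-algebra}, Int. Math. Res. Not. (2012).

\bibitem{PR} C.~Pasnicu and M.~R{\o}rdam, \emph{Purely infinite $C^{*}$-algebras of real rank zero}, J. Reine Angew. Math. \textbf{613} (2007).

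\bibitem{PeR} F.~Perera and M.~R{\o}rdam, \emph{AF-embeddings into $C^{*}$-algebras of real rank zero}, J. Funct. Anal. \textbf{217} (2004).

\bibitem{PW} N.~C. Phillips and N.~Weaver, \emph{The Calkin algebra has outer automorphisms}, Duke Math. J. \textbf{139} (2007).

\bibitem{Pi} M.~V. Pimsner, \emph{A class of $C^{*}$-algebras generalizing both Cuntz--Krieger algebras and crossed products by $\mathbb{Z}$}, Fields Inst. Commun. \textbf{12} (1997).

\bibitem{Rob12} L.~Robert, \emph{Classification of inductive limits of $1$-dimensional NCCW complexes}, Adv. Math. \textbf{231} (2012).

\bibitem{Rob16} L.~Robert, \emph{Remarks on $\mathcal{Z}$-stable projectionless $C^{*}$-algebras}, Glasg. Math. J. \textbf{58} (2016).

\bibitem{Ror95} M.~R{\o}rdam, \emph{Classification of certain infinite simple $C^{*}$-algebras}, J. Funct. Anal. \textbf{131} (1995).

\bibitem{Ror04} M.~R{\o}rdam, \emph{The stable and the real rank of $\mathcal{Z}$-absorbing $C^{*}$-algebras}, Internat. J. Math. \textbf{15} (2004).

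\bibitem{TW07} A.~S. Toms and W.~Winter, \emph{Strongly self-absorbing $C^{*}$-algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\bibitem{TW08} A.~S. Toms and W.~Winter, \emph{$\mathcal{Z}$-stable ASH algebras}, Canad. J. Math. \textbf{60} (2008).

\bibitem{We} F.~Wehrung, \emph{Non-measurability properties of interpolation vector spaces}, Israel J. Math. \textbf{103} (1998).

\bibitem{Zh} S.~Zhang, \emph{A Riesz decomposition property and ideal structure of multiplier algebras}, J. Operator Theory \textbf{24} (1990).

\end{thebibliography}

\end{document}
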